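\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage{microtype,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Kb}{{\overline K}}
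\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\pr}{pr}
\setlist{itemsep=3pt,topsep=5pt}

\title{The rational Picard group of simple Hurwitz spaces\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Picard rank conjecture over every algebraically closed field:
the stack of simply branched covers of a rational curve, of any degree
$d\ge2$ and genus $g\ge0$, has torsion Picard group. Over $\C$ this is a
recent theorem of Wen. In characteristic $p\le d$, covers can degenerate
inseparably while their branch points stay apart, and the usual comparison
with $\C$ is unavailable. We prove two comparison theorems that survive this
bad reduction. For nodal covers, specialization is bijective on
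$\ell$-adic cohomology in degrees at most two, for every $p$. For simple
covers it is bijective in all degrees $i\le p-4$. Neither range depends on
$d$ or $g$. The proof maps the Hurwitz space to a cone of spectral curves, in
which bad reduction is confined to a locus of large codimension, and then uses
the perversity of nearby cycles.
\end{abstract}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge0$, and let
$d\ge2$ and $g\ge0$. Consider maps $f:C\to P$ of degree $d$ between smooth
connected projective curves over $k$, of genera $g$ and $0$. Such a map is
\emph{simple} if it is separable and each fibre has at least $d-1$ points.
When $p=2$ we also require the different to have exponent two, its least
possible value, at each ramification point. Let $\U_{d,g,k}$ be the stack of
simple maps, taken up to isomorphism of source and target.

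The Picard rank conjecture predicts that this stack has no line bundle of
infinite order. We prove it with no hypothesis on the characteristic.

\begin{theorem}\label{thm:main}
For every algebraically closed field $k$, every $d\ge2$ and every $g\ge0$,
\[
                    \Pic(\U_{d,g,k})\otimes\Q=0 .
\]
\end{theorem}

For $k=\C$ the theorem is due to Wen \cite[Theorem 1.1]{Wen}, who completed
work of Deopurkar--Patel \cite{DP}, Mullane \cite{Mullane} and
Landesman--Levy \cite{LL}. We use his result. Its proof rests on braid groups
and complex configuration spaces. Such arguments reach characteristic $p$
through the fact that the Hurwitz space is a finite \'etale cover of a
configuration space over $\Z[1/d!]$; see \cite{Fulton} and
\cite[\S7]{EVW}. For $p\le d$ finiteness fails in general, because a simple
cover can specialize to an inseparable map without any collision of branch
points. In this range even irreducibility, left open by Fulton in 1969, was
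established only recently, by Christ--He--Tyomkin \cite{CHT2} using tropical
geometry. Explicit descriptions of the bad reduction are available in special
cases, notably in degree $p$ \cite{BO,Hippold}. Our argument does not need
such a description.

We deduce Theorem~\ref{thm:main} from a comparison of cohomology. Let $\cN$
be the space of finite flat maps $C\to\PP^1$ of degree $d$, where $C$ is a
connected nodal curve of arithmetic genus $g$ and the fibre over $\infty$
consists of $d$ numbered points. Let $\cX\subset\cN$ be the open set where $C$
is smooth and every fibre has at least $d-1$ points. Over $\C$, this is the
space of connected covers with transposition monodromy and boundary product
one that appears in \cite{LL,Wen}. Both spaces are smooth over $\Z$.

Suppose $p>0$. Let $O$ be a complete discrete valuation ring with residue
field $k$ and fraction field $K$ of characteristic zero, and fix a prime
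$\ell\ne p$. A smooth $O$-scheme $V$ has functorial specialization maps
\[
            \spe:H^i(V_\Kb,\Z_\ell)\longrightarrow H^i(V_k,\Z_\ell).
\]
When $V$ is not proper, they need not be injective or surjective.

\begin{theorem}[Nodal covers]\label{thm:nodal}
For all $d$, $g$ and $p$, the map
$\spe:H^i(\cN_\Kb,\Z_\ell)\to H^i(\cN_k,\Z_\ell)$ is bijective for $i\le2$.
\end{theorem}

\begin{theorem}[Simple covers]\label{thm:simple}
For all $d$, $g$ and $p$, the map
$\spe:H^i(\cX_\Kb,\Z_\ell)\to H^i(\cX_k,\Z_\ell)$ is bijective for
$i\le p-4$.
\end{theorem}

The case $i=0$ of Theorem~\ref{thm:nodal} gives a second proof of the
irreducibility theorem of \cite{CHT2}, which we do not use.
Theorem~\ref{thm:simple} carries part of the stable calculation into
characteristics dividing the order of the monodromy group. Put $N=2g+2d-2$,
and write $\Conf_N\subset\Aff^N$ for the space of squarefree monic polynomials
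of degree $N$. By \cite[Theorems 1.4.1 and 1.4.2]{LL}, for fixed $d$ and $i$
and large $g$, the spaces $\cX_\C$ and $\Conf_{N,\C}$ have the same rational
cohomology in degree $i$. Explicit ranges are given in \cite{Ma}. We obtain
the following consequence.

\begin{corollary}\label{cor:stable}
Fix $d\ge2$ and $p\ge5$. For all sufficiently large $g$, the group
$H^i(\cX_k,\Q_\ell)$ has dimension one for $i=0,1$ and vanishes for
$2\le i\le p-4$.
\end{corollary}

The range in Theorem~\ref{thm:simple} does not grow with $g$. It therefore
does not give asymptotic counts of extensions of $\mathbb F_q(t)$ when
$p\le d$, and we do not prove these. Nor do we determine the torsion group in
Theorem~\ref{thm:main}.

\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Range & Method & Location\\
\midrule
$p=0$ & Wen's theorem & \cite{Wen}\\
$g=0$ or $d=2$ & Explicit equations & \S\ref{sec:explicit}\\
$p>0$, $d\ge3$, $g\ge1$ & Specialization of nodal covers &
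  \S\S\ref{sec:cone}--\ref{sec:nodal}, \S\S\ref{sec:zero}--\ref{sec:completion}\\
Cohomology, $i\le p-4$ & Local degrees below $p$ & \S\ref{sec:tame}\\
\bottomrule
\end{tabular}
\end{center}

\subsection{The specialization argument in outline}
Equip a cover with a function $y$ having prescribed leading terms at infinity,
and take the characteristic polynomial $F(t,y)$. These polynomials fill an
affine space $\cA$, and every curve $F=0$ is \'etale over $\infty$. In
particular, no point of $\cA$ defines an inseparable cover.

The space $\cA$ is not proper, but rescaling $t$ and $y$ contracts it to a
point. For the purposes of nearby cycles this is as good as properness.
Informally, a cover with inseparable reduction is viewed from so far away that
it appears as a singularity of a separable cover.

It remains to show that these singularities are rare. Let $n$ be the dimension
of the space of covers equipped with $y$. Lowering the geometric genus by one
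removes two branch points and adds one parameter to $y$. Thus, in every
characteristic,
\begin{equation}\label{eq:intro-count}
  \dim\{F:\ F=0\text{ has geometric genus }g-j\}\le n-j .
\end{equation}
Nearby cycles are perverse, so a locus of codimension $c$ cannot affect
cohomology in degrees at most $c-2$. Outside codimension four our model is
smooth over $O$, which gives Theorem~\ref{thm:nodal}. Outside codimension
$p-2$ all local degrees are less than $p$, and this leads to
Theorem~\ref{thm:simple}.

The individual tools are familiar. Spectral curves are used as in \cite{BNR}.
The count \eqref{eq:intro-count} is an easy case of Zariski's dimension bound
for Severi varieties; see \cite{CHT1} for that bound in characteristic $p$.
Severi varieties are also used to study Hurwitz spaces in \cite{DP,CHT2}. The
contraction principle goes back to Springer \cite{Springer}, and its
compatibility with nearby cycles is a special case of Richarz's theorem
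\cite{Richarz}. The new point is that together they control the reduction of
the Hurwitz space.

\subsection{The Picard argument in outline}
Picard numbers can jump under specialization, so Theorem~\ref{thm:nodal} and
the vanishing over $\C$ do not suffice by themselves. We show that the
$S_d$-invariant part of $H^1(\cN_\C,\Q)$ is zero, and that the invariant part
of $H^2(\cN_\C,\Q)$ is spanned by divisors outside $\cX$. Both statements
specialize. The first removes the Picard variety in characteristic $p$. The
second then shows that each invariant line bundle is, rationally, supported on
the boundary.

\subsection{Conventions and reading guide}
We use $\Lambda=\Z/\ell^r$ as coefficients and pass to the limit over $r$. The
nearby cycles functor from the geometric generic fibre to the special fibre is
$\Psi$. It commutes with smooth pullback and proper pushforward, and
$\Psi\cL=\cL_k$ for a lisse sheaf $\cL$ on a smooth $O$-scheme. It is exact
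for the perverse $t$-structure, by Gabber's theorem
\cite[Corollaire 4.5]{Illusie}. The genus of a possibly disconnected curve is
$1-\chi(\OO_C)$. A nodal curve is allowed to be smooth.

Sections~\ref{sec:cone} and \ref{sec:nearby} are used throughout.
Section~\ref{sec:tame} is not needed for Theorem~\ref{thm:main}.

\section{Framed covers and the spectral cone}
\label{sec:cone}

In this section the base ring $O$ may be a field or a discrete valuation ring.
Choose $c_1,\ldots,c_d\in O$ whose differences are units. Let $t$ be the
coordinate on $\Aff^1\subset\PP^1$, and fix an integer $m\ge g+d+3$.

\subsection{Covers and their characteristic polynomials}
A \emph{framed cover} over an $O$-scheme $T$ is a finite locally free map
$f:C\to\PP^1_T$ of degree $d$, with an isomorphism
$f^{-1}(\infty)\cong\{1,\ldots,d\}\times T$. It is \'etale near $\infty$.
Hence the geometric fibres of $C$ are reduced, and a framed cover has no
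nontrivial automorphisms. For $\gamma\le g$, let $\cY_\gamma$ be the functor
of framed covers of genus $\gamma$. We allow arbitrary singularities and, for
now, disconnected curves.

Put $\cR=f_*\OO_C$. On a geometric fibre, a regular function vanishing over
$\infty$ is zero. Therefore $H^0(\cR(-1))=0$ and
\begin{equation}\label{eq:splitting}
 \cR\cong\bigoplus_{i=1}^d\OO(-k_i),\qquad k_i\ge0,\qquad
 \sum_i k_i=\gamma+d-1 .
\end{equation}
In particular $H^1(\cR(m-5))=0$.

Let $\cZ_\gamma$ parametrize framed covers together with a section
$y\in H^0(\cR(m))$ such that $y/t^m$ takes the value $c_i$ at the $i$th point
over $\infty$. By \eqref{eq:splitting},
\begin{equation}\label{eq:torsor}
 \cZ_\gamma\longrightarrow\cY_\gamma
 \quad\text{is a torsor under a vector bundle of rank }dm-(\gamma+d-1).
\end{equation}

Let $\cA$ be the affine space of polynomials
\[
     F=y^d+a_1(t)y^{d-1}+\cdots+a_d(t),\qquad \deg a_i\le im,
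\]
whose leading form is $\prod_i(y-c_it^m)$ when $t$ has weight $1$ and $y$ has
weight $m$. The equation $F=0$ defines a framed cover $C_F$ in the total space
of $\OO(m)$. Taking the characteristic polynomial of $y$ gives
\[
                       \pi:\cZ_\gamma\longrightarrow\cA .
\]
The substitution $(t,y)\mapsto(\lambda t,\lambda^my)$ defines an action of
$\Gm$ on both sides, and $\pi$ is equivariant. The coefficient of
$t^ay^{d-i}$ has weight $im-a$. Thus all coordinates on $\cA$ have positive
weight.

\begin{proposition}\label{prop:proper}
The functor $\cZ_\gamma$ is a scheme, and $\pi$ is projective. The functor
$\cY_\gamma$ is a separated scheme of finite type over $O$.
\end{proposition}
\begin{proof}
Let $\cR_F$ be the algebra of $C_F$ and let $\Delta(t)$ be the discriminant of
$F$ with respect to $y$. The leading coefficient of $\Delta$ is a unit. Hence
the cokernel $\mathcal Q=\cR_F^\vee/\cR_F$ of the trace form is a vector
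bundle of finite rank on $\cA$.

For a point of $\cZ_\gamma$ over $F$, the map $\cR_F\to\cR$ is an isomorphism
near $\infty$. The trace gives maps $\cR_F\to\cR\to\cR_F^\vee$ that are
injective on every fibre. Thus $\cR/\cR_F$ is a subbundle of $\mathcal Q$,
whose rank is determined by $\gamma$. Conversely, a subbundle of this rank
comes from a point of $\cZ_\gamma$ exactly when its preimage $\cR$ is stable
under $t$ and closed under multiplication. These are closed conditions: the
products lie in $\Delta^{-2}\cR_F$, and $\Delta^{-2}\cR_F/\cR$ is locally free
over the base. So $\cZ_\gamma$ is closed in a Grassmann bundle over $\cA$.

A framed cover splits canonically on the formal neighbourhood of $\infty$.
Since $H^0(\cR(-1))=0$, taking $m$ Laurent coefficients on each sheet embeds
$H^0(\cR(m-1))$ as a subbundle of a trivial bundle of rank $dm$. On the open
subfunctor of $\cY_\gamma$ where a given maximal minor of this embedding is
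invertible, there is a unique $y$ for which the corresponding coefficients
vanish. That subfunctor is therefore a locally closed subscheme of
$\cZ_\gamma$. Finitely many such subfunctors cover $\cY_\gamma$.

For separatedness, consider a framed cover over a discrete valuation ring. At
the generic point of the special fibre of $\PP^1$, the algebra $\cR$ is
\'etale, so it is the normalization in the generic fibre. Being locally free,
$\cR$ is determined by this stalk and its generic fibre.
\end{proof}

In a proper flat family with geometrically reduced fibres, the number of
geometric connected components is locally constant. Let $\cY\subset\cY_g$ and
$\cZ\subset\cZ_g$ be the open and closed subschemes of connected covers. Then
$\cX\subset\cN\subset\cY$ are open. The group $S_d$ acts on all three by
renumbering the fibre over $\infty$.

\subsection{Deformations and dimensions}

\begin{lemma}\label{lem:deform}
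\begin{enumerate}[label=\textup{(\alph*)}]
\item The scheme $\cY_\gamma$ is smooth over $O$ at every cover whose source
has embedding dimension at most three at each point.
\item At a cover with nodal source, its relative dimension is
$2\gamma+2d-2$.
\item Over a field, and for $r\ge1$, the covers having a fibre with at most
$d-r$ points have codimension at least $r-1$ among covers with smooth source.
\end{enumerate}
\end{lemma}
\begin{proof}
Over a neighbourhood of $\infty$ the cover is \'etale and deforms uniquely. So
an infinitesimal deformation of a framed cover is the same as a deformation of
the affine curve $C^\circ=f^{-1}(\Aff^1)$ together with the function $t$. The
function always lifts. Under the hypothesis of (a), the curve is locally
Cohen--Macaulay of codimension two in a smooth threefold. Its deformations
lift locally by lifting a Hilbert--Burch matrix \cite[\S8]{Hartshorne}, and
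local lifts can be glued on an affine scheme. This proves (a).

If $C$ is smooth, the first-order deformations have the form
$t+\varepsilon h$, where the function $h$ is taken modulo derivatives of $t$
along vector fields. Their dimension is the degree $2\gamma+2d-2$ of the
different. The nodes of an affine curve can be smoothed, so covers with smooth
source are dense in each fibre of the nodal locus. This proves (b).

For (c), mark distinct points $x_1,\ldots,x_b\in C^\circ$ and a value $t_0$.
Require $t-t_0$ to vanish to order at least $e_i$ at $x_i$. These $\sum e_i$
equations have independent differentials, because $h$ can have arbitrary jets
at the $x_i$. Their zero locus has dimension
$2\gamma+2d-2+(b+1)-\sum e_i$. Now take $\sum(e_i-1)\ge r$.
\end{proof}

Part (c) holds regardless of whether the ramification is tame. Put
\[
                            n=dm+g+d-1 .
\]
By \eqref{eq:torsor}, this is the relative dimension of $\cZ$ over its locus
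of nodal covers. Let $\Sigma_j\subset\cZ_{g-j}$ be the open set where the
source is smooth. For a reduced curve $C$, write $\wt C$ for its normalization
and $\delta(C)$ for the length of $\OO_{\wt C}/\OO_C$.

\begin{lemma}\label{lem:strata}
Work over an algebraically closed field.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The scheme $\Sigma_j$ has pure dimension $n-j$. If $(C,y)\in\cZ$ lies
over $F$ and $\delta(C)=j$, then $(\wt C,y)$ is a point of $\Sigma_j$ over
$F$. All points of $\cZ$ over $F$ have the same normalization and the same
value of $\delta$.
\item On a dense open subset of $\Sigma_j$, the curve $C_F$ is nodal.
\end{enumerate}
\end{lemma}
\begin{proof}
The dimension is
$(2(g-j)+2d-2)+dm-(g-j+d-1)=n-j$. The other assertions in (a) hold because
$C\to C_F$ is finite and birational.

For (b), fix a smooth framed cover. Since $H^1(\cR(m-5))=0$, the restriction
of $y$ to any subscheme of length at most four in $C^\circ$ can be prescribed
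freely. There are finitely many ramification points. A general $y$ has
nonzero differential at each of them and takes different values on them. In
particular $(t,y)$ is an immersion.

Pairs and triples of distinct points in a common fibre vary in families of
dimension one. It is two independent conditions for $y$ to be constant on a
given triple. For a pair whose points are not both ramified, it is two
independent conditions that the two branches meet and are tangent. A general
$y$ therefore gives neither triple points nor tangencies.
\end{proof}

\section{Nearby cycles on the cone}
\label{sec:nearby}

We now take $O$ as in the introduction. The first lemma is the substitute for
properness.

\begin{lemma}\label{lem:contract}
Let $M$ be a $\Gm$-equivariant constructible complex on $\cA_\Kb$. Then the
natural map
\[
          R\Gamma(\cA_\Kb,M)\longrightarrow R\Gamma(\cA_k,\Psi M)
\]
is an isomorphism.
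\end{lemma}
\begin{proof}
Let $\overline O$ be the integral closure of $O$ in $\Kb$, and let $B$ be
either $\Spec\overline O$ or $\Spec k$. Write $o:B\to\cA_B$ for the origin. We
claim that, for every bounded below equivariant complex $G$ on $\cA_B$,
\begin{equation}\label{eq:contract}
               R\Gamma(\cA_B,G)\xrightarrow{\ \sim\ }R\Gamma(B,o^*G).
\end{equation}
By the localization triangle we may assume $o^*G=0$. The weights are positive,
so the action extends to a morphism $a:\Aff^1\times\cA_B\to\cA_B$. The complex
$a^*G$ is the extension by zero of $\pr^*G$ from $\Gm\times\cA_B$. Its
cohomology vanishes, because both $\Aff^1\times\cA_B$ and
$\{0\}\times\cA_B$ have cohomology $R\Gamma(\cA_B,G)$ with coefficients in
$\pr^*G$. The identity of $R\Gamma(\cA_B,G)$ factors through this cohomology,
by restriction to $\{1\}\times\cA_B$. This proves the claim.

Let $G$ be the derived direct image of $M$ on $\cA_{\overline O}$. It is
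equivariant by smooth base change, and its restriction to $\cA_k$ is $\Psi M$.
The ring $\overline O$ is strictly henselian. So \eqref{eq:contract}
identifies both groups in the lemma with the stalk of $G$ at the origin of
$\cA_k$.
\end{proof}

The scheme $\cZ$ may have large components that contain no smooth cover. They
do no harm, because the next proposition measures dimensions in $\cA$ and not
in $\cZ$.

\begin{proposition}\label{prop:principle}
Let $V\subset\cZ$ be a $\Gm$-stable open subscheme, smooth over $O$ of
relative dimension $n$, on which $\pi$ is quasi-finite. Write
$j:V_\Kb\to\cZ_\Kb$ for the inclusion. Let $Z'\subset\cZ_k$ be an open set
that is a union of connected components of fibres of $\pi$, and suppose that
\[
                     \dim\pi(\cZ_k\setminus Z')\le n-c .
\]
Then the natural map
\[
        H^i(V_\Kb,\Lambda)\longrightarrow H^i(Z',\Psi Rj_*\Lambda)
\]
is bijective for $i\le c-2$.
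\end{proposition}
\begin{proof}
Let $\cZ\xrightarrow{\sigma}W\to\cA$ be the Stein factorization of $\pi$, and
put $M=R\sigma_*Rj_*\Lambda$. The map $W\to\cA$ is finite. Apply
Lemma~\ref{lem:contract} to the direct image of $M$ on $\cA_\Kb$. This gives
\[
                  H^i(V_\Kb,\Lambda)\cong H^i(W_k,\Psi M).
\]
The set $B=\sigma(\cZ_k\setminus Z')$ is closed of dimension at most $n-c$,
and $Z'=\sigma^{-1}(W_k\setminus B)$. By proper base change,
\[
          H^i(W_k\setminus B,\Psi M)=H^i(Z',\Psi Rj_*\Lambda).
\]
The map $V\to W$ is quasi-finite, so $M[n]$ lies in ${}^pD^{\ge0}$
\cite[Proposition 2.2.5]{BBD}. The same is then true of $\Psi M[n]$, and of
its exceptional inverse image on $B$. A complex in ${}^pD^{\ge0}(B)$ has no
cohomology sheaves in degrees below $-\dim B$. Hence $H^i_B(W_k,\Psi M)=0$ for
$i<c$, and the long exact sequence of cohomology with supports finishes the
proof.
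\end{proof}

\section{Nodal covers and degrees at most two}
\label{sec:nodal}

Let $\cZ^{\rm reg}\subset\cZ$ be the open set where $\cZ$ is smooth over the
base and $\pi$ is quasi-finite. Let $V\subset\cZ^{\rm reg}$ be the open and
closed part of relative dimension $n$. Both are stable under $\Gm$. Write
$\wt\cN$ for the preimage of $\cN$ in $\cZ$.

\subsection{The complement of the regular locus}

\begin{proposition}\label{prop:codim-four}
Over any algebraically closed field $\kappa$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\dim\pi(\cZ\setminus\cZ^{\rm reg})\le n-4$;
\item $\wt\cN\subset V$, and $\dim(V\setminus\wt\cN)\le n-2$.
\end{enumerate}
When $\kappa=k$, the same holds with $\cZ^{\rm reg}$ and $V$ formed over $O$.
\end{proposition}
\begin{proof}
Smoothness will always come from Lemma~\ref{lem:deform}(a), which is valid
over $O$. This accounts for the last assertion.

The points of $\cZ$ over $F$ are curves $C$ between $\wt C_F$ and $C_F$, all
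with the same value $j$ of $\delta(C)$. A singularity with $\delta=1$ is a
node or an ordinary cusp. It is determined by its branches, which must lie
over the singular locus of $C_F$. Consequently,
\begin{equation}\label{eq:finite}
 \parbox{0.8\textwidth}{a fibre of $\pi$ contains only finitely many curves
 whose singular points all have $\delta=1$.}
\end{equation}

We prove (a) for each $j$. For $j\ge4$ it follows from
Lemma~\ref{lem:strata}(a). For $j=3$, Lemma~\ref{lem:strata}(b) shows that
$C_F$ is nodal outside a set of dimension at most $n-4$. For such $F$, every
$C$ in the fibre is nodal. The fibre then lies in $\cZ^{\rm reg}$, by
\eqref{eq:finite} and Lemma~\ref{lem:deform}(a).

Suppose $j\le2$. The embedding dimension of a reduced curve singularity is at
most its multiplicity, and the multiplicity is at most $\delta+1$. So $\cZ$ is
smooth along the whole fibre, and only quasi-finiteness is in question. Let
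$D\subset\cZ$ be the locus where $C$ has a single singular point, with
$\delta=2$. By \eqref{eq:finite}, the fibre over $F$ is finite unless its
intersection with $D$ is infinite. It therefore suffices to prove
$\dim D\le n-3$.

The normalization $\wt C$ of a point of $D$ varies in dimension $N-4$. Given
$C$, the section $y$ varies in dimension $n-N$. We claim that, for fixed
$\wt C$, the curve $C$ varies in dimension at most one. Let $t_0$ be the image
of its singular point.

If $\wt C$ is \'etale over $t_0$, then $C$ is obtained by gluing two sheets
modulo $(t-t_0)^2$, or three sheets modulo $t-t_0$. The only continuous
parameter is $t_0$.

Otherwise $t_0$ is one of finitely many branch points. Let $R$ be the local
ring of the singular point, with maximal ideal $\mathfrak m$ and normalization
$\wt R$. There is a ring strictly between $R$ and $\wt R$. Indeed, one can take
$(\mathfrak m:\mathfrak m)$ unless this equals $\wt R$; in that case take the
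preimage of a two-dimensional subalgebra of $\wt R/\mathfrak m$. Thus
$\wt C\to C$ factors through a curve $C'$ having one node or cusp over $t_0$,
and there are finitely many choices for $C'$. The curve $C$ is obtained from
$C'$ by contracting to a point a subscheme of length two supported over $t_0$.
The singularity of $C'$ is planar, so these subschemes form a family of
dimension at most one. This proves the claim, and hence (a).

The inclusion in (b) follows from Lemma~\ref{lem:deform} and
\eqref{eq:finite}, since $\wt\cN$ is open. As $\pi$ is quasi-finite on $V$,
the part of $V$ where $\delta\ge2$ has dimension at most $n-2$. The remaining
points of $V\setminus\wt\cN$ have one cusp. The function $t$ descends to the
cuspidal curve, so the cusp sits at a ramification point of $\wt C$. These
points form a set of dimension at most $(N-2)+(n-N)=n-2$.
\end{proof}

\subsection{The comparison}

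\begin{proof}[Proof of Theorem~\ref{thm:nodal}]
Let $Z'\subset\cZ_k$ be the complement of the preimage of the closed set
$\pi(\cZ_k\setminus\cZ^{\rm reg})$. It lies in $\cZ^{\rm reg}$, where $V$ is
open, closed and smooth over $O$. So the restriction of $\Psi Rj_*\Lambda$ to
$Z'$ is the constant sheaf on $V_k\cap Z'$.
Propositions~\ref{prop:principle} and \ref{prop:codim-four}(a) show that the
composite
\[
 H^i(V_\Kb,\Lambda)\xrightarrow{\ \spe\ }H^i(V_k,\Lambda)
                      \longrightarrow H^i(V_k\cap Z',\Lambda)
\]
is bijective for $i\le2$.

By purity, deleting a closed set of codimension at least two from a smooth
variety does not change $H^i$ for $i\le2$. The complement of $V_k\cap Z'$ in
$V_k$ has codimension at least four, so $\spe$ is bijective for $V$ in these
degrees. By Proposition~\ref{prop:codim-four}(b), applied to both geometric
fibres, the same holds for $\wt\cN$. Finally, $\wt\cN\to\cN$ is an affine
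space bundle and does not change cohomology.
\end{proof}

\section{Small local degrees and the range \texorpdfstring{$i\le p-4$}{i at most p-4}}
\label{sec:tame}

Theorem~\ref{thm:simple} is empty for $p\le3$, so assume $p\ge5$. The
discriminant of the trace form, normalized to be monic, defines a morphism
\[
                       \beta:\cY\longrightarrow\Aff^N .
\]
We have $\cX=\beta^{-1}(\Conf_N)$, and $\beta$ is \'etale on $\cX$. It need
not be finite there. We will show that it behaves as if it were near every
cover of small local degree.

\subsection{The tame locus}
The \emph{local degree} of a cover at $x\in C$ is the length at $x$ of the
fibre through $x$. It is the sum of the ramification indices of the branches
at $x$, and it is upper semicontinuous. Let $\cY^{\rm t}\subset\cY$ be the
open set where every local degree is less than $p$. It contains $\cX$. Let
$\cZ^{\rm t}$ be its preimage in $\cZ$.

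\begin{lemma}\label{lem:wild-codim}
We have $\dim\pi(\cZ_k\setminus\cZ^{\rm t})\le n-(p-2)$.
\end{lemma}
\begin{proof}
Suppose $C$ has local degree at least $p$ at a point with $b$ branches. Then
$j=\delta(C)\ge b-1$. If $b\ge p$, apply Lemma~\ref{lem:strata}(a). Otherwise
$\wt C$ has a fibre with at most $d-(p-b)$ points. By
Lemma~\ref{lem:deform}(c), the pair $(\wt C,y)$ lies in a subset of $\Sigma_j$
of dimension at most $n-j-(p-b-1)\le n-(p-2)$.
\end{proof}

\begin{lemma}\label{lem:fibres}
Every geometric fibre of $\beta:\cY^{\rm t}_k\to\Aff^N_k$ is proper. In
particular it is open and closed in the corresponding fibre of $\cY_k$.
\end{lemma}
\begin{proof}
Fix a monic polynomial $a(t)$. If $C\in\cY^{\rm t}$ has discriminant $a$, then
$\wt C$ is tamely ramified, and its branch points are roots of $a$. The tame
fundamental group of the complement of these roots is topologically finitely
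generated \cite[Expos\'e XIII]{SGA1}. So there are only finitely many
possibilities for the framed cover $\wt C$.

Fix one, with algebra $\wt\cR$. A subalgebra $\cR\subset\wt\cR$ of discriminant
$a$ contains $a\wt\cR$ over $\Aff^1$, and has a prescribed colength at each
root of $a$. These subalgebras form a closed subscheme of a product of
Grassmannians. Those defining connected covers form an open and closed part of
it.

At a root of $a$, the idempotents of the completion of $\wt\cR$ correspond to
sets of points of $\wt C$ over that root. The local degrees of $\cR$ there are
less than $p$ exactly when its completion contains the idempotents of some
partition of these points into blocks of total ramification index less than
$p$. For each partition this is a closed condition. Thus the fibre of
$\cY^{\rm t}$ is covered by the images of finitely many projective schemes. It
is separated and of finite type, so it is proper.
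\end{proof}

\subsection{Nearby cycles on the tame locus}
The next lemma is a local form of the comparison argument in
\cite[\S7]{EVW}.

\begin{lemma}\label{lem:conf}
Let $E\to\Aff^N_O$ be \'etale, let $j:E^\circ\to E$ be the preimage of
$\Conf_N$, and let $\cL$ be a lisse $\Lambda$-sheaf on $E^\circ$. Then
$\Psi Rj_{\Kb*}\cL\to Rj_{k*}\cL$ is an isomorphism.
\end{lemma}
\begin{proof}
Pull back to $E$ the Fulton--MacPherson space of $N$ ordered points of
$\Aff^1$ \cite{FM}. The result $\widehat E$ is smooth over $O$ and proper over
$E$. Over $E^\circ$ it is an $S_N$-torsor, and the complement of this torsor
is a relative normal crossings divisor. The generic points of the divisor have
characteristic zero, so the pullback of $\cL$ is tamely ramified along it. Its
derived direct image on $\widehat E$ is therefore locally acyclic over $O$ and
commutes with base change \cite[Th.\ finitude, Appendice]{SGA45}. This is the
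assertion for $\widehat E$. Push forward to $E$ and take derived
$S_N$-invariants.
\end{proof}

\begin{proposition}\label{prop:tame}
Let $j:\cX_\Kb\to\cY_\Kb$ be the inclusion. Restriction gives an isomorphism
\[
   R\Gamma(\cY^{\rm t}_k,\Psi Rj_*\Lambda)\xrightarrow{\ \sim\ }
   R\Gamma(\cX_k,\Lambda).
\]
\end{proposition}
\begin{proof}
The scheme $\cX$ is smooth over $O$, and its generic fibre is connected by the
theorem of Clebsch and Hurwitz. So $\cX$ is irreducible. Let $Y'$ be the
normalization of its closure in $\cY^{\rm t}$. As $Y'$ is finite over
$\cY^{\rm t}$, we may compute the left side on $Y'_k$.

Let $T$ be the normalization of $\Aff^N_O$ in the function field of $\cX$.
Then $\beta$ lifts to a birational morphism $b:Y'\to T$. By Zariski's main
theorem, $b$ restricts to an open immersion on $\cX$.

We claim that $b$ is proper over a neighbourhood of each $z\in b(Y'_k)$. The
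completed local ring $\widehat\OO_{T,z}$ is a domain, since $T$ is normal and
excellent. The fibre $b^{-1}(z)$ is proper by Lemma~\ref{lem:fibres}. By
\cite[(5.5.1)]{EGA}, the scheme
$\widehat Y=Y'\times_T\Spec\widehat\OO_{T,z}$ has an open and closed subscheme
that is proper over $\widehat\OO_{T,z}$ and contains this fibre. The preimage
of $\cX$ is dense in $\widehat Y$ by flatness, and it is open in
$\Spec\widehat\OO_{T,z}$. Thus $\widehat Y$ is irreducible and equals its
proper part. Properness descends to the local ring and spreads to a
neighbourhood. This proves the claim.

Let $T^\circ$ be the union of these neighbourhoods. Then
$b^{-1}(T^\circ)\to T^\circ$ is proper and surjective, and its source contains
$Y'_k$. Since $\cX=\beta^{-1}(\Conf_N)$, the part of $T^\circ$ over $\Conf_N$
is $\cX\cap T^\circ$. In particular it is \'etale over $\Conf_N$, and its
special fibre is $\cX_k$.

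Near any point of $T^\circ_k$, and after \'etale localization on $\Aff^N$, the
scheme $T^\circ$ is finite over $\Aff^N$. Apply Lemma~\ref{lem:conf} to the
direct image of $\Lambda$ from the resulting finite \'etale cover of
$E^\circ$. It shows that, on $T^\circ_k$, the nearby cycles of the direct image
of $\Lambda_{\cX_\Kb}$ are the direct image of $\Lambda_{\cX_k}$. Proper base
change along $b$ gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
In Proposition~\ref{prop:principle}, take for $V$ the preimage of $\cX$ in
$\cZ$, and put $Z'=\cZ^{\rm t}_k$. The map $\pi$ is injective on $V$, because a
smooth cover is the normalization of its spectral curve.

A connected component of a fibre of $\pi$ is proper, so $\beta$ is constant on
it. By Lemma~\ref{lem:fibres}, such a component lies in $Z'$ or is disjoint
from it. By Lemma~\ref{lem:wild-codim}, we may take $c=p-2$. The map
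$\cZ\to\cY$ is an affine space bundle, so smooth base change and homotopy
invariance give
\[
  H^i(\cX_\Kb,\Lambda)\xrightarrow{\ \sim\ }
  H^i(\cY^{\rm t}_k,\Psi Rj_*\Lambda)\qquad(i\le p-4).
\]
Its composite with the isomorphism of Proposition~\ref{prop:tame} is $\spe$.
\end{proof}

\section{The input from characteristic zero}
\label{sec:zero}

In this section we work over $\C$, with $d\ge3$ and $g\ge1$. Let $\cH$ be the
variety of simple covers of the fixed line $\PP^1$, so that
$\U_{d,g}=[\cH/\PGL_2]$. Let $\cH^{\rm aff}$ be the open set where $\infty$ is
not a branch point. The map $\cX\to\cH^{\rm aff}$ is an $S_d$-torsor.

\subsection{Holomorphic forms and purity}

\begin{lemma}\label{lem:forms}
A smooth projective model of $\cH$ has no nonzero holomorphic forms of degree
one or two.
\end{lemma}
\begin{proof}
The map from $\cH$ to the coarse space of $\U_{d,g}$ has unirational general
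fibre. Hence models of the two spaces have the same holomorphic forms, and we
may use either. A nonzero holomorphic $i$-form gives a nonzero class of type
$(i,0)$ on every dense open set.

For $d\ge6$ and $g\ge9$, Wen proves $H^1(\cH,\Q)=H^2(\cH,\Q)=0$
\cite[\S6.3]{Wen}. For $(d,g)=(6,7)$ and $(7,8)$, he proves that the stack of
all pencils, which is birational to $\U_{d,g}$, has $H^1=0$ and has $H^2$
spanned by divisor classes \cite[Proposition 7.3]{Wen}.

In the remaining cases the Hurwitz space is unirational. These are $g\le8$
with $d\ge g$ \cite[Corollary 1.2]{ST}, the range $d\le5$ with $g>d$
\cite{AC}, and the pair $(6,8)$ \cite{Geiss}.
\end{proof}

\begin{lemma}\label{lem:pure}
For $i\le2$, the Hodge structure $H^i(\cN,\Q)$ is pure of weight $i$.
\end{lemma}
\begin{proof}
Form $V\subset\cZ$ over $\C$ as in Section~\ref{sec:nodal}. Let $\overline V$
be the normalization of $\cA$ in $V$. It is finite over $\cA$ and contains $V$
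as a dense open set. Let $M$ be the direct image on $\cA$ of the intersection
complex of $\overline V$, shifted so that it comes from $\Q$ on $V$. It is
$\Gm$-equivariant and pure of weight zero in the sense of \cite{Saito}.

The group $H^i(\cA,M)$ has weights at least $i$. By the argument for
\eqref{eq:contract}, it equals the $i$th cohomology of the stalk of $M$ at the
origin, which has weights at most $i$. So it is pure.

Let $B=\pi(\cZ\setminus\cZ^{\rm reg})$. Outside $B$ the map $V\to\cA$ is
finite, and $M$ is the direct image of $\Q_V$. The complex $M[n]$ is perverse,
and $\dim B\le n-4$. As in Proposition~\ref{prop:principle}, it follows that
$H^i(\cA,M)=H^i(V\setminus\pi^{-1}B,\Q)$ for $i\le2$. This group is
$H^i(\cN,\Q)$, exactly as in the proof of Theorem~\ref{thm:nodal}.
\end{proof}

\subsection{Boundary divisors span}

\begin{proposition}\label{prop:zero}
We have $H^1(\cN,\Q)^{S_d}=0$. The group $H^2(\cN,\Q)^{S_d}$ is spanned by the
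classes of $S_d$-invariant divisors supported on $\cN\setminus\cX$.
\end{proposition}
\begin{proof}
Choose an $S_d$-equivariant smooth compactification $\overline\cN$. By
Lemma~\ref{lem:pure}, restriction maps $H^i(\overline\cN,\Q)^{S_d}$ onto
$H^i(\cN,\Q)^{S_d}$ for $i\le2$. An invariant holomorphic form on
$\overline\cN$ descends to a holomorphic form on any smooth projective model of
$\cH$. In degrees one and two it is zero by Lemma~\ref{lem:forms}. This proves
the first assertion. By the Lefschetz theorem on $(1,1)$-classes, it also shows
that $H^2(\cN,\Q)^{S_d}$ is spanned by Chern classes of invariant line bundles.

Some power of every line bundle on $\cH$ is $\PGL_2$-linearizable
\cite[Corollary 1.6]{GIT}. Thus Wen's theorem
$\Pic(\U_{d,g})\otimes\Q=0$ shows that $\Pic(\cH)$ is torsion. The same follows
for the open set $\cH^{\rm aff}$, and hence for $\Pic(\cX)^{S_d}$, by taking
norms. So a power of any invariant line bundle on $\cN$ is represented by a
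divisor outside $\cX$. Averaging makes this divisor invariant.
\end{proof}

The spaces $\cX\subset\cN$ are defined over $\Q$. Hence
Proposition~\ref{prop:zero} holds with $\Q_\ell$-coefficients over every
algebraically closed field of characteristic zero.

\section{Completion of the proof}
\label{sec:completion}

We define $\cH$ and $\cH^{\rm aff}$ over $k$ as in the preceding section. A
line bundle on a reduced space has at most one linearization for a smooth
connected group without characters \cite[Proposition 1.4]{GIT}. Therefore
$\Pic(\U_{d,g,k})$ injects into $\Pic(\cH)$.

\subsection{Genus zero and degree two}
\label{sec:explicit}

For $g=0$, the stack $\U_{d,0,k}$ is the quotient by
$\PGL_2\times\PGL_2$ of an open subset of $\PP^{2d+1}$ that misses the
resultant hypersurface. That open set has finite Picard group, and
$\Pic(\U_{d,0,k})$ injects into it.

For $d=2$ and $g\ge1$, a cover has an equation $y^2+uy=v$, where $u$ and $v$
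are binary forms of degrees $g+1$ and $2g+2$. Thus $\cH$ is the quotient stack
of an open subset of an affine space by the group of substitutions
$y\mapsto\lambda y+w$. Its Picard group is generated by the character
$\lambda$. If $p\ne2$, the discriminant of $u^2+4v$ is a nowhere vanishing
semi-invariant of nonzero weight. If $p=2$, the discriminant of $u$ has this
property. In both cases $\Pic(\cH)$ is finite.

\subsection{Chern classes detect line bundles}

\begin{lemma}\label{lem:pic}
Let a finite group $\Gamma$ act on a smooth connected variety $W$ over $k$. If
$H^1(W,\Q_\ell)^\Gamma=0$, then
\[
     c_1:\Pic(W)^\Gamma\otimes\Q_\ell\longrightarrow H^2(W,\Q_\ell(1))
\]
is injective.
\end{lemma}
\begin{proof}
Let $\alpha:W\to A$ be the Albanese map. It is injective on $H^1$ with
$\Q_\ell$-coefficients. By the theorem of the base for a normal
compactification of $W$, the quotient $\Pic(W)/\alpha^*\Pic^0(A)$ is finitely
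generated \cite[Theorem 17]{Kollar}.

Put $e=\sum_{\gamma\in\Gamma}\gamma$. The image of $e$ on $\Pic^0(A)$ is an
abelian variety whose rational Tate module embeds in
$H^1(W,\Q_\ell(1))^\Gamma=0$. It is therefore zero, and $P=e\Pic(W)$ is
finitely generated. Moreover $P\otimes\Q=\Pic(W)^\Gamma\otimes\Q$.

The Kummer sequence embeds $\varprojlim\Pic(W)/\ell^r$ in
$H^2(W,\Z_\ell(1))$. The composite
\[
  P\otimes\Z_\ell\longrightarrow\varprojlim\Pic(W)/\ell^r
       \xrightarrow{\ e\ }P\otimes\Z_\ell
\]
is multiplication by $|\Gamma|$. So the first map has torsion kernel.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p=0$, apply \cite{Wen} and the Lefschetz principle. By
\S\ref{sec:explicit}, we may assume $p>0$, $d\ge3$ and $g\ge1$. Let $L$ be a
line bundle on $\cH$. We show first that $L$ is torsion on $\cH^{\rm aff}$,
and then that it is torsion on $\cH$.

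After a finite extension of $O$, the divisors of Proposition~\ref{prop:zero}
are defined over $K$. Let $D_1,\ldots,D_s$ be their closures in $\cN_O$. They
are $S_d$-invariant Cartier divisors, since $\cN_O$ is regular. They are
disjoint from $\cX_O$, since $\cX_O$ is open. Specialization commutes with
$S_d$ and with Chern classes of line bundles on $\cN_O$. Therefore
Theorem~\ref{thm:nodal} shows that $\cN_k$ is connected, that
$H^1(\cN_k,\Q_\ell)^{S_d}=0$, and that the classes $c_1(\OO(D_a)|_{\cN_k})$
span $H^2(\cN_k,\Q_\ell(1))^{S_d}$. By Lemma~\ref{lem:pic}, the line bundles
$\OO(D_a)|_{\cN_k}$ span $\Pic(\cN_k)^{S_d}\otimes\Q$. Each is trivial on
$\cX_k$.

Let $\cX'\to\cH^{\rm aff}$ be the $S_d$-torsor numbering the fibre over
$\infty$. It is open in $\cX_k$, and equal to it unless $p=2$. Pull $L$ back
to $\cX'$, extend it to the smooth variety $\cN_k$, and take the product of
its $S_d$-translates. The result is invariant, so it is torsion on $\cX'$,
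where it agrees with $L^{\otimes d!}$. Taking the norm shows that $L$ is
torsion on $\cH^{\rm aff}$. Hence a power of $L$ is represented by a divisor
$D$ supported where $\infty$ is a branch point.

A simple cover has $b$ branch points, where $b=2g+2d-2$ for $p\ne2$ and
$b=g+d-1$ for $p=2$. In both cases $b\ge3$. Consider the reduced closed
subspace of $\cH\times(\PP^1)^b$ parametrizing orderings of the branch points,
and let $\cH'$ be the normalization of a component dominating $\cH$. It is
finite and surjective over the irreducible space $\cH$. By taking norms again,
it suffices to show that $L$ is torsion on $\cH'$.

The branch points define $\PGL_2$-equivariant maps $t_i:\cH'\to\PP^1$. The
group acts transitively on $\PP^1$ with smooth connected stabilizer. Thus each
$t_i^{-1}(\infty)$ is reduced and irreducible, and the pullback of $D$ is a
combination of these $b$ Cartier divisors. For $i\ne j$ the map $(t_i,t_j)$
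misses the diagonal, so $t_i^*\OO(1)\otimes t_j^*\OO(1)$ is trivial. Applying
this to three distinct indices shows that every $t_i^*\OO(2)$ is trivial.
Therefore $L$ is torsion, and so is $\Pic(\U_{d,g,k})$.
\end{proof}

\end{document}
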